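\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\Os}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\QQ}{\mathfrak Q}
\newcommand{\MM}{\mathfrak M}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\KM}{K^{\mathrm M}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The motivic Whitehead theorem for smooth varieties in characteristic zero}
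\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero in which $-1$ is a sum of squares, we prove that every $\A^1$-homology equivalence between $\A^1$-connected smooth varieties is an $\A^1$-weak equivalence. There is no assumption on the dimensions or on the fundamental sheaves. As an application, the complement of any closed embedding of $\A^{n-2}$ in $\A^n$ has the $\A^1$-homotopy type of the punctured plane. Both statements fail over every formally real field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whitehead's theorem says that a homology equivalence between simply connected spaces is a weak equivalence, and Dror extended it to nilpotent spaces (see \cite{Dror}). Knot complements show that some assumption is needed: they all have the homology of a circle. In this paper we show that in the motivic homotopy theory of Morel and Voevodsky (see \cite{MV}) over $\C$, connected smooth varieties need no further assumption.

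The motivic Whitehead theorem for $\A^1$-simply connected spaces follows from Morel's Hurewicz theorem \cite{Morel}. Asok, Fasel and Hopkins extended it to simple spaces \cite[Theorem 4.2.2]{AFH}, and Asok, Bachmann and Hopkins to nilpotent spaces \cite[Theorem 5.2]{ABH}. However, the fundamental sheaf of a variety is rarely known, and it is not nilpotent even for the plane minus two points (see Example \ref{extwo}). We call a field \emph{non-real} if $-1$ is a sum of squares in it. Our main result is the following.

\begin{theorem}[Whitehead theorem]\label{main}
Let $k$ be a non-real field of characteristic zero and let $X,Y$ be $\A^1$-connected smooth $k$-varieties. A morphism $X\to Y$ of the $\A^1$-homotopy category which induces isomorphisms on all $\A^1$-homology sheaves is an isomorphism.
\end{theorem}

In particular, an $\A^1$-connected smooth variety is $\A^1$-contractible as soon as its simplicial suspension is.

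Algebraic knots are a natural test case. In order to study Abhyankar's rectification problem, Wendt and Wittich \cite{WW} attach an Alexander module to the complement of an embedding $\A^1\to\A^3$. Frolov and Dorofeev \cite{FD} prove that over $\C$ such a complement has fundamental sheaf $\KMW_2$, by using a nodal projection and the nilpotence of finitely many Milnor-Witt symbols. They ask over which fields this sheaf is always abelian \cite[Question 0.5]{FD}. Theorem \ref{main} gives a positive answer for all non-real fields of characteristic zero, and determines the whole homotopy type in every dimension.

\begin{theorem}\label{knots}
Let $k$ be a field of characteristic zero and $n\geq3$. The complement of every closed embedding $\A^{n-2}_k\to\A^n_k$ is $\A^1$-weakly equivalent to $\A^2_k\setminus\{0\}$ if and only if $k$ is non-real.
\end{theorem}

The reason behind Theorem \ref{main} is that fundamental sheaves become nilpotent once the dimension of the test schemes is bounded.

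\begin{theorem}\label{nilp}
Let $k$ be a non-real field of finite transcendence degree over $\Q$ and $t\geq0$. There is an integer $c$ such that $\pi_1^{\A^1}(X)(F)$ is nilpotent of class at most $c$ for every pointed $\A^1$-connected smooth $k$-variety $X$ and every finitely generated field $F/k$ of transcendence degree at most $t$.
\end{theorem}

Indeed, a commutator of length $n$ depends on $n$ units, and is governed by their symbol in Milnor-Witt $K$-theory. Bass's conjecture, which goes back to \cite{BT}, predicts that $\KM_n(F)$ is torsion for $n>d+1$ if $F$ has transcendence degree $d$ over $\Q$. We do not prove this conjecture. The following weaker statement is enough for us, and we include its proof.

\begin{theorem}\label{vanish}
For each $d\geq0$ there is an integer $N_d$ with the following property. If $F$ has transcendence degree at most $d$ over $\Q$ and $n\geq N_d$, then $\KM_n(F)$ is torsion. If moreover $F$ is non-real, then $\KMW_n(F)=0$.
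\end{theorem}

In Section \ref{secwh} we deduce Theorems \ref{main} and \ref{nilp} from Theorem \ref{vanish}.

In Section \ref{secsymb} we prove Theorem \ref{vanish}. As Bass and Tate do for global fields, we play finite generation against divisibility. The divisibility comes from small zeros of diagonal quadratic forms, which we find by the circle method on average over the coefficients (compare \cite{BD} over $\Z$).

In Section \ref{secex} we give examples and prove Theorem \ref{knots}.

Appendix \ref{secmean} contains the mean value estimate needed for the circle method, and Appendix \ref{secstrong} collects the properties of strongly $\A^1$-invariant sheaves which we use.

\section{The Whitehead theorem}\label{secwh}

In this section, we show that the fundamental sheaf of a smooth variety is generated by families of copies of $\Gm$. We then determine the structure of such sheaves and prove Theorem \ref{main}.

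\subsection{Conventions and notations}

The field $k$ has characteristic zero. Sheaves are Nisnevich sheaves on smooth $k$-schemes, extended as usual to essentially smooth schemes. We write \emph{strong} for strongly $\A^1$-invariant and \emph{strict} for strictly $\A^1$-invariant, and we use Appendix \ref{secstrong} freely. The $\A^1$-homotopy and $\A^1$-homology sheaves are denoted by $\pi_i$ and $H_i$. Strict sheaves form an abelian category with a right exact tensor product $\otimes$, and $\widetilde H_0(\Gm^{\wedge n})=\KMW_n=(\KMW_1)^{\otimes n}$ for $n\geq1$.

For a strong sheaf $G$, let $G_{-j}(U)$ be the group of pointed maps $\Gm^{\wedge j}\wedge U_+\to G$.

\begin{definition}[Effective sheaf]
We denote by $G^{(j)}$ the smallest strong subsheaf of $G$ containing the image of the evaluation map $\Gm^{\wedge j}\wedge G_{-j}\to G$. It is normal, and $G=G^{(0)}\supset G^{(1)}\supset\cdots$. We call $G$ \emph{effective} if $G=G^{(1)}$.
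\end{definition}

\subsection{Generators and contractions}

\begin{proposition}\label{eff}
If $X$ is a pointed $\A^1$-connected smooth variety, then $G=\pi_1(X)$ is effective.
\end{proposition}

\begin{proof}
Put $S=G/G^{(1)}$. By Lemma \ref{image}, $S$ is $\A^1$-invariant and $S(V)\to S(k(V))$ is injective for smooth irreducible $V$. We show that this map is surjective. By injectivity, it suffices to extend the class of $g\in G(k(V))$ to each henselian local ring $O$ of $V$.

If $O$ has dimension one, it is the henselisation of $\A^1_\kappa$ at the origin, where $\kappa$ is its residue field. Gluing by $g$ gives a $G$-torsor on $\A^1_\kappa$, which is trivial. Hence $g=g'g''$ with $g'\in G(\mathbb G_{m,\kappa})$ and $g''\in G(O)$. We may assume that $g'(1)=1$, and then $g'$ lies in $G^{(1)}$.

In general, let $g$ be defined outside a divisor $Z$. By Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK}, there is locally an \'etale map $V\to\A^1_W$ which embeds $Z$ as a closed subscheme finite over $W$, with preimage $Z$. We henselise $W$. Gluing as before gives $g=g'g''$ with $g'\in G(\A^1_W\setminus Z)$ and $g''\in G(V)$. We may assume that $g'$ is trivial along a constant section avoiding $Z$. By the first case, the class of $g'$ extends to the whole generic fibre $\A^1_{k(W)}$. It is therefore constant, hence trivial.

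Thus $S(V)=S(k(V))$ for all $V$. Consequently every $S$-torsor on $X$ is trivial, since a generic section extends. The canonical map $X\to BG$ then lifts to $BG^{(1)}$, which forces $G^{(1)}=G$.
\end{proof}

\begin{lemma}\label{abelian}
If $k$ is non-real, there is an integer $r$ such that $G_{-r}$ is abelian for every strong sheaf $G$.
\end{lemma}

\begin{proof}
Choose $r\geq3$ such that the Pfister form $\langle\langle-1,\dots,-1\rangle\rangle$ with $r-1$ entries is hyperbolic. Recall that $\KMW_2=\pi_1(\Sigma\Gm^{\wedge2})$ is the free strong sheaf on $\Gm^{\wedge2}$ \cite{Morel}. So a section $w$ of $G_{-r}$, viewed as a function of two of its variables $a,b$, is obtained by applying a homomorphism to $[a][b]\in\KMW_2$.

Since $[u^2][-1]=0$, the value of $w$ is trivial when one variable is a square and another is $-1$. The kernel of $\KMW_2(k)\to I^2(k)$ is generated by the symbols $[u^2][v]$ (see \cite{MorelI}). Hence $w(a_1,\dots,a_{r-1},-1)$, for $a_i\in k^*$, does not change when two of the $a_i$ are replaced by two elements with the same Pfister form. By the chain equivalence theorem \cite[Chapter X, \S1]{Lam}, it only depends on the isometry class of $\langle\langle a_1,\dots,a_{r-1}\rangle\rangle$. Therefore
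\[w(-1,\dots,-1)=w(1,\dots,1,-1)=1.\]

For sections $x,y$ of $G_{-r}$, the commutator $z(a,b)=[x(a),y(b)]$ is a section of $G_{-2r}$. Applying $[u][u]=[u][-1]$ to each pair $(a_i,b_i)$ gives $z(a,a)=z(a,-1,\dots,-1)=1$.
\end{proof}

\subsection{The structure of effective sheaves}\label{substr}

In this subsection, $k$ is non-real and has finite transcendence degree over $\Q$.

\begin{lemma}\label{tensor}
For each $t$ there is an integer $n$ such that, for every strict sheaf $M$, the sheaf $\KMW_n\otimes M$ vanishes on smooth schemes of dimension at most $t$.
\end{lemma}

\begin{proof}
This sheaf is a quotient of $\widetilde H_0(\Gm^{\wedge n}\wedge M)$. We use two known results. First, for $n\geq3$ and any pointed space $W$, the sheaf $\widetilde H_0(\Gm^{\wedge n}\wedge W)$ is the sheaf $\pi_{0,0}$ of the $\mathbb P^1$-suspension spectrum of $\Gm^{\wedge n}\wedge W$ (Bachmann \cite{Bach}; this also follows from the Freudenthal theorem of \cite{ABH2}). Second, if $\mathcal E$ is a connective $n$-effective $\mathbb P^1$-spectrum and $F/k$ is a field, then $\pi_{0,0}\mathcal E(F)$ is generated by the transfers of the groups $\KMW_n(E)\cdot\pi_{n,n}\mathcal E(E)$ for $E/F$ finite (Levine \cite{Levine}).

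By Theorem \ref{vanish}, for large $n$ these groups vanish whenever $F/k$ has transcendence degree at most $t$. We conclude because sections of a strict sheaf are determined at generic points.
\end{proof}

Let $G$ be effective. The sheaf $R=H_0(G)$ is a ring, and an action of $G$ on a strict sheaf is the same as an $R$-module structure. Let $I\subset R$ be the augmentation ideal. Products such as $I^nM$ denote images of tensor products in the category of strict sheaves.

\begin{lemma}\label{nak}
With $t,n$ as in Lemma \ref{tensor}, $I^nM$ vanishes in dimension at most $t$ for every strict $G$-module $M$. In particular, $M=IM$ implies $M=0$.
\end{lemma}

\begin{proof}
Let $V\subset I$ be the image of $\widetilde H_0(\Gm\wedge G_{-1})=\KMW_1\otimes\widetilde H_0(G_{-1})$. The stabiliser of $1\in R/RV$ is strong and contains the generators of $G$, so it equals $G$. Hence $I=RV$, and $I^nM$ is a quotient of $\KMW_n\otimes M'$ for some $M'$.
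\end{proof}

\begin{proposition}\label{structure}
An effective sheaf $G$ has strong normal subsheaves $P_0\supset\dots\supset P_{r+1}=1$ with the following properties.
\begin{enumerate}
\item Each $G/P_j$ is strong and each $P_j/P_{j+1}$ is strict. For $j<r$, the action of $G$ on $P_j/P_{j+1}$ is trivial.
\item There is a tower of strong quotients $G_n$ of $G/P_0$ such that $G_1=1$ and $G_{n+1}\to G_n$ has strict central kernel. With $t,n$ as in Lemma \ref{tensor}, $G/P_0\to G_n$ is an isomorphism in dimension at most $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The multiplicative group $1+I/I^n$ is an iterated central extension of strict sheaves, so it is strong. By Lemma \ref{nak}, in any bounded dimension it coincides with $1+I$ for large $n$. Hence $1+I$ is a strong sheaf of groups too. Let $P=P_0$ be the kernel of $G\to1+I$ and let $G_n$ be the image of $G$ in $1+I/I^n$. By Lemma \ref{image}, (2) holds and $G/P$ is strong.

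Take $r$ as in Lemma \ref{abelian} and put $P_j=P^{(j)}$ for $j\leq r$. These sheaves are normal in $G$. By construction, $P$ acts trivially on every strict $G$-module, and in particular on $P_{-r}$. So $P_r$ is central in $P$, hence strict, and $P/P_r$ is strong.

Let $j<r$ and assume that $P/P_{j+1}$ is strong. The commutator of a section of $G_{-1}$ with a section of $P_{-j}$ is a section of $P_{-j-1}$. Thus each generator of $P_j$ is fixed modulo $P_{j+1}$ by the generators of $G$. By Lemma \ref{gen}, $G$ acts trivially on $P_j/P_{j+1}$. This sheaf is therefore central and strict, and $P/P_j$ is strong. We conclude by descending induction, since $G/P_j$ is an extension of $G/P$ by $P/P_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilp}]
Combine Propositions \ref{eff} and \ref{structure} with Lemma \ref{nak} for the module $P_r$. They give a central series of $\pi_1(X)(F)$ of length at most $2n+r$.
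\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may choose base points and assume that $f:X\to Y$ is pointed.

\textbf{First step: we may assume that $k$ is finitely generated.} A smooth irreducible variety $X$ is $\A^1$-connected if and only if the inclusion of some dense open subset $U$ is null-homotopic. For necessity, consider the generic point. For sufficiency, note that $X$ is then a retract of $X/U$, which is $\A^1$-connected \cite[Lemma 6.1.4]{MorelS}. By continuity (see \cite[Appendix C]{Hoyois}), the varieties, the map $f$ and these null-homotopies descend to a finitely generated non-real subfield. So does the vanishing of the cone of $f$ on $\A^1$-chain complexes, as this cone is compact.

From now on Subsection \ref{substr} applies to $H=\pi_1(X)$ and $G=\pi_1(Y)$. We replace $X$ and $Y$ by their $\A^1$-localisations.

\textbf{Second step: $H\to G$ is surjective.} Let $E$ be a strong quotient of $G$ and let $A$ be a strict normal subsheaf of $E$ such that $H\to E/A$ is surjective. We claim that the image $H'$ of $H$ in $E$ is $E$. The sheaf $H'\cap A$ is strict and is normal in $E=AH'$. With $M=A/(H'\cap A)$, we have
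\[E/(H'\cap A)=M\rtimes H'/(H'\cap A).\]
This gives a surjective homomorphism $G\to M/IM$ which is trivial on $H$. It is zero by the Hurewicz theorem, since $H_1(f)$ is surjective. So $M=0$ by Lemma \ref{nak}, which proves the claim.

By induction, $H$ surjects onto every $G_n$, hence onto $G/P_0$ by Proposition \ref{structure}(2). Applying the claim $r+1$ more times, we find that it surjects onto $G$.

\textbf{Third step: the homotopy fibre $\Phi$ of $f$ is acyclic.} Suppose that $M=\widetilde H_i(\Phi)$ is its first nonzero reduced homology sheaf. The space $X$ is the homotopy quotient of $\Phi$ by $\Omega Y$. The $\A^1$-chain complex functor $C$ preserves colimits and takes products to tensor products. So the fibre of $C(X)\to C(Y)$ is the realisation of the bar construction $\widetilde C(\Phi)\otimes C(\Omega Y)^{\otimes\bullet}$. Since $H_0(\Omega Y)=R$, its homology in degree $i$ is $M/IM$. This vanishes by assumption, contradicting Lemma \ref{nak}.

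\textbf{Fourth step: $\Phi$ is contractible.} It is connected by the second step. By the third, $\pi_1(\Phi)$ has no nontrivial homomorphism to a strict sheaf. Going down the series given by Proposition \ref{structure} for $H$, we see that $\pi_1(\Phi)\to H$ is trivial. Hence $\pi_1(\Phi)$ is a quotient of $\pi_2(Y)$. It is then abelian, hence strict, hence trivial. By the Hurewicz theorem $\Phi$ is contractible. \qed

\section{How to show that long symbols vanish}\label{secsymb}

In this section, which is independent of the previous one, we prove Theorem \ref{vanish}. We first treat most symbols whose entries lie in a fixed linear system. The relation we use is the following (see \cite[Lemma 1.3]{Milnor}):
\begin{equation}\label{st}
\{a_1,\dots,a_s\}=0\quad\text{if}\quad a_1+\dots+a_s\in\{0,1\}.
\end{equation}

\subsection{Assumptions and notations}\label{ass}

Let $\X$ be an integral regular scheme of dimension $d+1$, flat and projective over $\Z$, with function field $F$ and a very ample line bundle $L$. We view $\Gamma_j=H^0(\X,L^j)$ as a subgroup of $F$ by dividing by the $j$-th power of a fixed nonzero section of $L$.

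The geometric fibres $\X_\kappa$ have dimension $d$ and tangent spaces of dimension at most $d+1$. So a general projection embeds each of them in $\mathbb P^{2d+1}_\kappa$, and a single projection works in all but finitely many characteristics. By Serre vanishing, every large integer $D$ has the following property:
\begin{itemize}
\item[$(*)$] for all $\kappa$ and all $j\geq D$, the forms of degree $j$ on $\mathbb P^{2d+1}_\kappa$ surject onto $H^0(\X_\kappa,L^j)=\Gamma_j\otimes\kappa$.
\end{itemize}

Fix a large $D$, then a prime $\ell$ which is large in terms of $\X,L,D$, and put $\Os=\Z[\zeta_\ell]$. Then $F'=F\otimes\Os$ is a field, $2$ is unramified in $\Os$, and all residue fields of $\Os$ have at least $\ell$ elements. We give $\Os\otimes\R$ a structure of $\C$-algebra.

For $j\in\{1,2,3\}$ put $A_j=\Gamma_{jD}\otimes\Os\subset F'$ and $\T_j=\operatorname{Hom}(A_j,\R/\Z)$. By $(*)$, $A_1A_1=A_2$ and $A_1A_2=A_3$. For $u\in A_1$ and $\chi\in\T_{j+1}$, we define $u\chi\in\T_j$ by $a\mapsto\chi(ua)$. We fix $\Z$-bases, which give sup norms $|\cdot|$ on the $A_j\otimes\R$ and their duals, and distances $\|\cdot\|$ to the origin on the $\T_j$. The ranks of $A_1$ and $A_3$ are $m$ and $m'$, and $e(s)=\exp(2\pi is)$.

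Finally, $n$ is an integer \emph{depending only on $d$} which is large enough for Lemma \ref{mixing} and Proposition \ref{mean}, and $N=3n(n+2)$.

\subsection{Good tuples}

We will repeatedly replace entries of a tuple by new ones, and need conditions which survive this operation.

\begin{definition}[Good tuple]
Let $\Omega$ be a probability space, $\B\subset\Omega^n$ a symmetric event and $0<\eta<1$. For $w\in\Omega^j$, let $P(w)$ be the probability that $w$ followed by $n-j$ random elements lies in $\B$. A tuple $b\in\Omega^N$ is \emph{$(\B,\eta)$-good} if $P(w)<\eta^{n-j}$ for all its subtuples $w$ of length $j\leq n$. In particular none of its subtuples lies in $\B$.

For $x\in\Omega^I$ with $I\subset\{1,\dots,N\}$, the \emph{hybrids} of $b$ and $x$ are the tuples obtained by replacing $b_i$ with $x_i$ for $i$ in a subset of $I$.
\end{definition}

\begin{lemma}\label{good}
A random tuple is good with probability $1-O_N(\eta^{-n}\Pr(\B))$. If $b$ is good and $x$ has a law whose marginals on at most $n$ coordinates have density at most $\Delta$, then all hybrids are good with probability $1-O_N(\Delta\eta)$.
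\end{lemma}

\begin{proof}
If $v$ is a random tuple, the expectation of $P(w,v)$ is $P(w)$. Apply Markov's inequality, with $w$ empty for the first statement and with $w$ a subtuple of $b$ for the second.
\end{proof}

\subsection{Solving congruences}

Let $\p$ be a maximal ideal of $\Os$, of norm $q$. Put $(\q,\q')=(\p,\p)$ if $q$ is odd and $(\q,\q')=(\p^3,\p^4)$ if $q$ is even. For tuples $b,x$ in $A_1$, put $Q_b(x)=\sum b_ix_i^2$. Its class modulo $\q'$ only depends on $b$ and on $x$ modulo $\q$.

We call $x$ \emph{smooth} if $\sum b_ix_iA_1=A_3$ modulo $\p$. We call $b$ \emph{mixing} if, for uniform $x$ modulo $\q$, the probability that $x$ is not smooth and the $L^1$-distance from the law of $Q_b(x)\bmod\q$ to the uniform law are both at most $1/100$.

\begin{lemma}\label{mixing}
If $n$ is large in terms of $d$, the proportion of non-mixing $n$-tuples is $O(q^{-3})$, with a constant depending only on $\X,L,D$.
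\end{lemma}

\begin{proof}
A tuple with a mixing subtuple is mixing. So it suffices to obtain the bound $O(q^{-1})$ for some length depending on $d$.

Put $h=2\lfloor D/(8d+8)\rfloor$. Let $\mathcal Y$ be the set of monomials of degree $D$ in $2d+2$ variables which are the product of a squarefree monomial, an $h$-th power, and a power of one variable with exponent less than $h$. Its size is bounded in terms of $d$. Every monomial of degree at least $2D$ is divisible by some $y\in\mathcal Y$: remove one copy of each variable with odd exponent, then remove powers of the variable with largest exponent, $h$ at a time, until degree $D$ has been removed. If the monomial has degree $3D$, what remains is a square.

Consider the following Zariski open conditions on tuples of length $3|\mathcal Y|^2$:
\begin{enumerate}
\item the elements $b_ia^2$, for $a\in A_1$, span $A_3$ modulo $\p$;
\item $x$ is smooth;
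\item the fibre of $Q_b\bmod\q$ has the expected dimension at $x$.
\end{enumerate}
For even $q$, condition (3) refers to Witt coordinates, in which $(b,x)\mapsto Q_b(x)$ is a fixed polynomial map over $\mathbb F_2$.

These conditions are nonempty over the algebraic closure of $\Os/\p$. For (1) and (2), use $(*)$ and entries in $\mathcal Y$. For odd $q$, (2) implies (3). For even $q$, it suffices to find $b$ for which $Q_b$ is surjective. For each $y,y'\in\mathcal Y$, two entries $y,-y$ give the values $y((v+y')^2-v^2)=yy'^2+2yy'v$, and the sums of these cover a coset of $2A_3$. One more entry for each $y\in\mathcal Y$ gives all classes modulo $2$.

All degrees are bounded independently of $\p$ and $\ell$, so each condition fails with probability $O(1/q)$. By B\'ezout's theorem, the part of the law of $Q_b(x)$ which comes from points satisfying (3) has density $O(1)$.

Under (1), the nontrivial Fourier coefficients of the law of $Q_b(x)$ are at most $q^{-1/2}$. Indeed, a nontrivial character is $\psi\circ\lambda$, with $\psi$ a primitive character of $\Os/\q$ and $\lambda\neq0$ linear, and $\lambda\circ Q_b\neq0$. If the polar form of $\lambda\circ Q_b$ is nonzero, its radical has index at least $q$, and squaring the sum gives the bound. Otherwise $q$ is even and $\lambda\circ Q_b$ is additive with image $4\Os/\q$, so the sum vanishes.

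Now concatenate two such tuples. Use the density bound for the first, the Fourier bound for the second, and Parseval's identity. Since $q\geq\ell$ is large, the result is mixing outside a proportion $O(1/q)$ of the $b$.
\end{proof}

Let $\B_\p$ be the set of non-mixing $n$-tuples modulo $\q$, and let $\eta_0>0$ be small in terms of $N$.

\begin{lemma}\label{local}
Let $b\in A_1^N$ be $(\B_\p,\eta_0)$-good and let $|I|\geq n(n+2)$. There is $x\in(A_1/\q A_1)^I$ such that $\sum_Ib_ix_i^2\equiv0\bmod\q'$, all hybrids are $(\B_\p,\eta_0)$-good, and $x$ stays smooth when any $n$ indices are deleted.
\end{lemma}

\begin{proof}
Split $I$ into $n+2$ blocks of size at least $n$. They are mixing. For one block, the part of the law of $Q_b(x)\bmod\q'$ which comes from smooth $x$ is invariant under translation by $\q A_3$. (For even $q$, vary $x$ by multiples of $4$.) Keep only the smooth $x$ at whose value this part has density at most $2$. The resulting density $\delta$ satisfies $\delta\leq2$ and $\|\delta-1\|_1\leq6/100$.

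The convolution of two such densities is at least $1/2$ everywhere, so the convolution of all $n+2$ is at least $2^{-n-1}$. Choose $x$ uniformly among the solutions of the congruence which were kept in every block. Any $n$ indices avoid some block, so their marginal has density at most $2^{n+2}$. We conclude by Lemma \ref{good}.
\end{proof}

\subsection{Most symbols are torsion}

Let $\mathcal E\subset A_1^N$ be the set of tuples which have a zero entry or whose symbol in $\KM_N(F')$ has infinite order.

\begin{proposition}\label{most}
For every surjective homomorphism $\pi:\Z^a\to A_1^N$, the upper density of $\pi^{-1}(\mathcal E)$ in large cubes centred at $0$ is $O(1/\ell)$, with a constant depending only on $\X,L,D$.
\end{proposition}

\begin{proof}
We use parameters $Y,z,\eta^{-1},R,T$, each large in terms of the preceding ones. Call $\p$ \emph{small} if it lies over a prime number at most $z$. Let $\QQ$ and $\QQ'$ be the products of the ideals $\q$ and $\q'$ for small $\p$.

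\textbf{First step: random elements.} Let $\Omega=(A_1\otimes\R)\times A_1/R!A_1$, with the product of a standard complex Gaussian law and the uniform law. A point $(\beta,c)\in\Omega$ stands for the element of the class $c$ closest to $T\beta$. For large $T$ this random element is diffuse in the sense of Appendix \ref{secmean}, with a constant independent of the parameters. If we restrict it to a class modulo $\QQ$, the constant depends on $z$ only.

For such an element $x$, restricted or not, put $f(\psi)=\E\,e(\psi(x^2))$. The major arcs $\MM_R\subset\T_3$ consist of the $\chi=\tau+\xi/T^3$ with $R!\tau=0$ and $|\xi|\leq R$. On them, for $b=(\beta,c)$ with $\beta$ bounded, we have uniformly
\begin{equation}\label{major}
f(b\chi)=S(c\tau)\,g(\beta\xi)+o(1)\qquad(T\to\infty),
\end{equation}
where $S$ and $g$ are the analogues of $f$ for the finite and Gaussian components of $x$.

The key point is that $0<g\leq1$. Indeed, $g$ is the Gaussian mean of $e(\operatorname{Re}Q)$ for a complex quadratic form $Q$. In a suitable unitary basis $Q=\sum\lambda_iw_i^2$ with $\lambda_i\geq0$, and the mean is $\prod(1+4\pi^2\lambda_i^2)^{-1/2}$.

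For a tuple $(\beta_i,c_i)_{i\in J}$, put
\[\rho_J=\int_{|\xi|\leq R}\prod_{i\in J}g(\beta_i\xi)\,d\xi,\qquad\sigma_J=\sum_\tau\prod_{i\in J}|S(c_i\tau)|,\]
where $\tau\neq0$ is killed by $R!$ and its order has no prime factor at most $z$. Both quantities decrease when $J$ grows. Applying Proposition \ref{mean} and \eqref{major} to unrestricted elements, we see that
\[\sum_{R!\tau=0}\bigl(\E_c|S(c\tau)|^2\bigr)^{n/2}\cdot\int_{|\xi|\leq R}\bigl(\E_\beta\,g(\beta\xi)^2\bigr)^{n/2}d\xi\]
is bounded independently of $R$. Hence for $|J|=n$ we have $\E\rho_J=O(1)$, and $\E\sigma_J\to0$ as $z\to\infty$, uniformly in $R$.

\textbf{Second step: the conditions.} Let $\B_1\subset\Omega^n$ be the event that some $|\beta_i|>\log Y$, or $\rho_J>Y$, or $\sigma_J>1/2$. It has probability $O(1/Y)$, and it does not involve the components of the $c_i$ at small primes.

Let $\B_2$ be the event that some $b_i$ is zero, or that
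\[T^{3m'}\int_{\T_3\setminus\MM_R}\prod_{i\in J}|f_i(b_i\chi)|\,d\chi>Y^{-2}\]
for some choice of classes modulo $\QQ$ defining the $f_i$. By Proposition \ref{mean}, it has probability at most $\eta^{n+1}$ when $R$ and $T$ are large.

We call $b\in\Omega^N$ \emph{admissible} if it is good for $(\B_1,Y^{-1/(n+1)})$, for $(\B_2,\eta)$, and for $(\B_\p,\eta_0)$ for all small $\p$.

\textbf{Third step: for admissible $b$, some equation $\sum_{i\in I}b_ix_i^2=0$ has a solution all of whose hybrids with $b$ are admissible.} For $|I|\geq n$ we have $1/Y\leq\rho_I\leq Y$. The lower bound comes from positivity and the region $|\xi|\ll1/\log Y$. Put $\gamma=1/(n+2)$. Starting from $I=\{1,\dots,N\}$, delete at most $n$ indices whenever this multiplies $\rho_I$ by more than $Y^\gamma$. This happens fewer than $2(n+2)$ times. We end with $|I|\geq n(n+2)$ and
\[\rho_{I\setminus J}\leq Y^\gamma\rho_I\quad\text{for all }|J|\leq n.\]

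Lemma \ref{local} provides classes modulo $\QQ$. Let the $x_i$ be independent random elements restricted to these classes. For $I'=I\setminus J$ with $|J|\leq n$ and $w\in A_3$, Fourier inversion and \eqref{major} give
\[T^{3m'}\Pr\Bigl(\sum_{I'}b_ix_i^2=w\Bigr)=\mathfrak S(w)\int_{|\xi|\leq R}e(-\xi(w)/T^3)\prod_{I'}g(\beta_i\xi)\,d\xi\]
up to an error of at most $2Y^{-2}$. Here $\mathfrak S(w)$ is the density at $w$ of the law of the sum modulo $R!$.

This density is a product of two factors. The factor at primes larger than $z$ lies in $[1/2,3/2]$, because $\sigma_{I'}\leq1/2$. At small primes, by smoothness and Hensel's lemma, the sum is uniform on a coset of $\QQ'A_3$. So the other factor is $0$ or $\nu=|A_3/\QQ'A_3|$, and it is $\nu$ for $I'=I$ and $w=0$. It follows that
\[T^{3m'}\Pr\Bigl(\sum_Ib_ix_i^2=0\Bigr)\geq\nu\rho_I/4,\qquad T^{3m'}\Pr\Bigl(\sum_{I\setminus J}b_ix_i^2=w\Bigr)\leq2\nu\rho_{I\setminus J}.\]

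Condition $x$ on the equation. Its marginals on at most $n$ indices then have density at most $8Y^\gamma$ with respect to the restricted laws. By Lemma \ref{good}, the probability that some hybrid is not admissible is
\[O\bigl(Y^{\gamma-1/(n+1)}\bigr)+O\bigl(Y^\gamma|A_1/\QQ A_1|^n\eta\bigr)<1.\]

\textbf{Fourth step: conclusion.} Let $K\subset\KM_N(F')$ be generated by the symbols of admissible tuples. Their entries lie in a finite set, so $K$ is finitely generated. For $b,x$ as in the third step, \eqref{st} gives $\prod_{i\in I}(\{b_i\}+2\{x_i\})=0$. Multiplying by the other entries of $b$ and expanding, we find that the symbol of $b$ lies in $2K$. Hence $K=2K$, and $K$ is finite.

So no admissible tuple lies in $\mathcal E$. The tuples which fail to be good at some small $\p$ form a periodic set $\mathcal E_1$, of density $\ll\sum_\p q^{-3}\leq\ell\sum_{q\geq\ell}q^{-3}\ll1/\ell$. The other two conditions fail with probability $O(\varepsilon)$, where $\varepsilon=Y^{-1/(n+1)}+\eta$. Each tuple of norm at most $T$ has probability $\gg T^{-mN}$, so $\mathcal E\setminus\mathcal E_1$ has upper density $O(\varepsilon)$. Its preimage under $\pi$ has upper density $O_\pi(\varepsilon)$, while $\pi^{-1}(\mathcal E_1)$ has the same density as $\mathcal E_1$. Since $\varepsilon$ is arbitrarily small, the result follows.
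\end{proof}

\subsection{Proof of Theorem \ref{vanish}}

We may assume that $F$ is finitely generated of transcendence degree $d$. We show that every symbol $\{a_1,\dots,a_s\}$ of length $s=2N(d+2)^2$ is torsion. By transfer, we may enlarge $F$ by finite extensions. We adjoin $\zeta_3$ and apply de Jong's alteration theorem, in the form \cite[Theorem 1.2.5]{Temkin}. Then $F$ has a model $\X$ as in Subsection \ref{ass} on which the divisors of all the $a_i$ are supported in one strict normal crossings divisor. No residue field of $\X$ is $\mathbb F_2$.

\textbf{First step: moving the entries.} Let $O$ be the semilocal ring of $\X$ at finitely many points. We claim that any product of $d+2$ of the $\{a_i\}$ lies in the ideal of $\KM_*(F)$ generated by $O^*$. It suffices to treat $\{t_0,\dots,t_{d+1}\}$, where the $t_j$ are local equations of components of the divisor. If two coincide, use $\{t,t\}=\{t,-1\}$. Otherwise they have no common zero. By the Chinese remainder theorem there are units $u_j$ such that $u=\sum u_jt_j$ is a unit, and the relation $\prod\{u_jt_j/u\}=0$ proves the claim.

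A unit of $O$ is a quotient of two sections of a power of $L$ which do not vanish at the given points. Apply the claim $d+2$ times, each time at the generic points of the common zero locus of the sections already obtained. This writes a product of $(d+2)^2$ of the $\{a_i\}$ as a combination of symbols containing a \emph{block}, by which we mean sections $s_0,\dots,s_{d+1}$ without common zero on $\X$. It thus suffices to show that a product of $2N$ blocks is torsion. Taking powers, we may assume that all the sections lie in one $\Gamma_h$.

\textbf{Second step: making the entries random.} Take $D$ so large that Proposition \ref{most} applies to $D$ and to $D-h$, and that $\sum_js_j\Gamma_{D-h}=\Gamma_D$ for each block. For each block choose $c_0,\dots,c_{d+1}\in\Gamma_{D-h}\otimes\Os$ and put $c=\sum s_jc_j$. If these elements are nonzero, then $\prod\{s_jc_j/c\}=0$. So the block lies in the ideal generated by $\{c\}$ and the $\{c_j\}$.

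Our product therefore lies in the ideal generated by symbols of $N$ new elements which have the same degree and come from different blocks. Each such $N$-tuple is a surjective linear function of our choices, and their number does not depend on $\ell$. For large $\ell$, Proposition \ref{most} gives a choice for which all of them have nonzero entries and torsion symbols. This proves the first statement.

\textbf{Third step: non-real fields.} If $F$ is non-real, it has cohomological dimension at most $d+2$. Let $i>d+3$ and let $p$ be a prime. By the norm residue theorem \cite{Voe}, $\KM_i(F)/p=0$, and the $p$-torsion of $\KM_i(F)$ is a quotient of $H^{i-1}(F,\mu_p^{\otimes i})=0$. So $\KM_i(F)=0$ for $i\geq s$. The powers of the fundamental ideal satisfy $I^i(F)=I^{i+1}(F)$ for all $i>d+3$, so they vanish by the Arason-Pfister theorem. Finally, $\KMW_i(F)$ embeds in $\KM_i(F)\times I^i(F)$ (see \cite{MorelI}). \qed

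\section{Examples}\label{secex}

In this section, we prove the two directions of Theorem \ref{knots}. We then check that Theorem \ref{main} covers varieties which are not nilpotent.

\begin{example}[Knots over non-real fields]
Let $k$ be non-real and let $Z\subset\A^n_k$ be a closed subscheme isomorphic to $\A^{n-2}_k$. Its canonical bundle is trivial. By Serre's construction and the Quillen-Suslin theorem, its ideal is generated by two polynomials. They define a map $f:\A^n\setminus Z\to\A^2\setminus\{0\}$. By homotopy purity, the suspension of $f$ is the projection $(\mathbb P^1)^{\wedge2}\wedge Z_+\to(\mathbb P^1)^{\wedge2}$, which is an equivalence. So $f$ is an $\A^1$-homology equivalence. Complements of closed subsets of codimension two in affine spaces are $\A^1$-connected, and Theorem \ref{main} shows that $f$ is an $\A^1$-weak equivalence.
\end{example}

\begin{example}[The trefoil]
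Shastri's map $t\mapsto(t^3-3t,\,t^4-4t^2,\,t^5-10t)$ is a closed embedding over $\Q$ whose real points form a long trefoil knot (see \cite{Shastri}). Take its product with $\A^{n-3}$. Suppose that the complement is equivalent to $\A^2\setminus\{0\}$ over a formally real field. The equivalence descends to a finitely generated subfield, and such a subfield embeds in $\R$. Real realisation then shows that the trefoil group is $\Z$, which is false. So Theorem \ref{main} fails over every formally real field.
\end{example}

\begin{example}[The plane minus two points]\label{extwo}
This variety is the join of $\Gm$ and $\A^1\setminus\{0,1\}$, so it is equivalent to $\Sigma(\Gm^{\wedge2}\vee\Gm^{\wedge2})$. Let $t_1,t_2$ be noncommuting variables. Sending $(a,b)$ in the $i$-th copy to $1+\{a,b\}t_i$ defines a homomorphism from the fundamental sheaf to the units of the algebra $\bigoplus_j\KM_{2j}\otimes\Z\langle t_1,t_2\rangle_j$, truncated above degree $c$. An iterated commutator of length $c$ is sent to
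\[1+\{a_1,b_1,\dots,a_c,b_c\}\,(\operatorname{ad}t_1)^{c-1}(t_2),\]
which is not $1$ for independent variables $a_i,b_i$. Thus the fundamental sheaf is not nilpotent, and the class in Theorem \ref{nilp} must grow with $t$.
\end{example}

\appendix

\section{A mean value estimate}\label{secmean}

In this appendix, we keep the notations of Subsection \ref{ass} and put $A_0=\Z$. Implied constants, as well as $C$ and $K$, may depend on all the data except $T\geq2$ and $\theta\in(0,1]$. It is essential that the exponents $C_0,C_1,C_2$ depend only on $d$.

\begin{lemma}\label{square}
Let $j\in\{2,3\}$ and $C_0=2\cdot6^{2d+2}$. If $W\subset A_1\otimes\R$ has codimension $r$, then the span of $W\cdot W\cdot A_{j-2}$ has codimension at most $C_0r$ in $A_j\otimes\R$.
\end{lemma}

\begin{proof}
After complexifying and using $(*)$, we may work in a product of copies of the polynomial ring in $2d+2$ variables. Its monomials are pairs $(\sigma,\alpha)$, where $\sigma$ is a factor and $\alpha$ an exponent. Order them lexicographically, with $\sigma$ first. All but $r$ monomials of degree $D$ are leading terms of elements of $W$.

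Write each exponent $\gamma$ of degree $jD$ as $\alpha_1+\dots+\alpha_j$, where each $\alpha_i$ has degree $D$ and $|\alpha_i-\gamma/j|<1$. If $(\sigma,\alpha_1)$ and $(\sigma,\alpha_2)$ are leading terms for $W$, then $(\sigma,\gamma)$ is a leading term for the span. A given exponent occurs among the $\alpha_i$ for at most $6^{2d+2}$ values of $\gamma$.
\end{proof}

Let $\Sigma_j(\theta)$ be the set of $\chi\in\T_j$ for which at least $\theta T^m$ elements $u\in A_1$ satisfy $|u|\leq T$ and $\|u\chi\|\leq T^{1-j}$. If this holds with both bounds multiplied by $B\geq1$, then $\chi\in\Sigma_j(\theta/CB^C)$. Indeed, we can sort the pairs $(u,u\chi)$ into boxes of sides $T$ and $T^{1-j}$ and take differences in the fullest box. We call this the \emph{box argument}.

\begin{lemma}\label{cover}
Let $j\in\{2,3\}$ and $C_1=10C_0+2$.
\begin{enumerate}
\item If $\chi\in\Sigma_j(\theta)$, then $\|q\chi\|\leq(2/\theta)^KT^{-j}$ for some integer $1\leq q\leq(2/\theta)^K$.
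\item The set $\Sigma_j(\theta)$ is covered by $O(\theta^{-C_1})$ sets of diameter at most $T^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=T^{1-j}$.

(1) If $\theta^2T=O(1)$, use Dirichlet's theorem. Otherwise let $a$ be a basis vector of $A_1$. Some segment of length $T/8$ parallel to $a$ contains $\gg\theta T$ of the elements $u$. Two of them differ by $q_aa$ with $0<q_a\ll1/\theta$, and two differ by $\mu q_aa$ with $\theta^2T\ll\mu\leq T/8$. For $\alpha=q_aa\chi$ we have $\|\alpha\|\leq2\delta$, so $\mu\|\alpha\|\leq1/4$ and $\mu\|\alpha\|=\|\mu\alpha\|\leq2\delta$. Thus $\|\alpha\|\ll\theta^{-2}T^{-j}$. Take $q=\prod_aq_a$ and use $A_1A_{j-1}=A_j$.

(2) Fix an integer $\Lambda$ which is large in terms of $K$ and of the constants $C$ below, none of which depends on $\Lambda$. By the box argument we may assume that $T=\Lambda^h$. We attach a type to each $\chi\in\Sigma_j(\theta)$, count the types, and cover each type.

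\textbf{First step: ranks.} Let $U_k$ be the set of $u$ with $|u|\leq\Lambda^k$ and $\|u\chi\|\leq\delta$. For $1\leq k\leq h$, choose a maximal sequence in $\Lambda^{-k}U_k$ in which each vector is at distance at least $1/\Lambda$ from the span of the preceding ones. Let $W_k$ be its span, of codimension $r_k$. Unit vectors of $W_k$ are combinations of the chosen vectors with coefficients at most $C\Lambda^m$.

As $\Lambda^{-k}U_k$ lies within $1/\Lambda$ of $W_k$, the box argument gives $|U_k|\leq C\Lambda^{m-r_k}|U_{k-1}|$. It also gives $|U_k|\leq C\Lambda^{m(k-k')}|U_{k'}|$ for $k'<k$, which we use across runs of levels with $r_k=0$. With $r=\sum r_k$, we obtain $\theta\leq C^{2r+2}\Lambda^{-r}$. Hence
\begin{equation}\label{rank}
\Lambda^r\ll\theta^{-2}.
\end{equation}

\textbf{Second step: types.} By Lemma \ref{square} and compactness, the subspaces of codimension $s$ are covered by finitely many charts with the following property. Each chart has a set $\Delta$ of at most $C_0s$ basis vectors of $A_j$ such that, for all $W,W'$ in the chart and all real linear forms $\xi$ on $A_j$,
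\begin{equation}\label{chart}
|\xi|\leq C\max_{a\in\Delta}|\xi(a)|+C\max|\xi(ww'a')|.
\end{equation}
Here $w\in W$ and $w'\in W'$ are unit vectors and $a'$ runs over the basis of $A_{j-2}$. The \emph{type} of $\chi$ is a sequence of charts containing the $W_k$.

If $q\leq\Lambda^k\leq(\theta/2)^KT/C$, with $q$ as in (1), then $U_k$ contains all elements of $qA_1$ of norm at most $\Lambda^k$, so $r_k=0$. The levels with $r_k>0$ thus lie in a fixed set of at most $2K\log_\Lambda(2/\theta)+3$ levels, which has $O(1/\theta)$ subsets. Given these levels, there are at most $C^r\ll1/\theta$ choices of charts, by \eqref{rank}. So there are $O(\theta^{-2})$ types.

\textbf{Third step: covering one type.} Put $\varepsilon_k=\Lambda^{-jk-1}$ and let $k\leq h-2m-6$. Let $\chi,\chi'$ have the same type, and suppose that $\chi-\chi'$ lifts to a real form $\xi$ with $|\xi|\leq\varepsilon_k$. For $u\in U_k(\chi)$ and $u'\in U_k(\chi')$, the number $\xi(uu'a')$ has absolute value at most $C\Lambda^{2k}\varepsilon_k<1/2$. It is also within $C\Lambda^k\delta$ of an integer. So it is at most $C\Lambda^k\delta$, and the last term of \eqref{chart} is at most
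\[C\Lambda^{2m-k}\delta\leq\varepsilon_{k+1}/2.\]
If in addition $|\xi(a)|\leq\varepsilon_{k+1}/\Lambda$ for $a\in\Delta$, then $|\xi|\leq\varepsilon_{k+1}$.

Hence, within one type, a set of diameter at most $\varepsilon_k$ splits into at most $\Lambda^{5C_0r_k}$ sets of diameter at most $\varepsilon_{k+1}$. The first level and the last $2m+6$ levels cost a bounded factor. By \eqref{rank}, each type is covered by $O(\theta^{-10C_0})$ sets of diameter at most $T^{-j}$.
\end{proof}

Fix $c\geq1$. A random element of $A_1$ is \emph{diffuse} with constant $c$ if it takes each value $b$ with probability at most $cT^{-m}\exp(-|b|^2/cT^2)$. For $\chi\in\T_3$, let $\varphi(\chi)$ be the supremum of $\E_b|\E_x\,e(\chi(bx^2))|^2$ over independent diffuse $b$ and $x$. Recall that $\MM_R$ is the set of $\tau+\xi/T^3$ with $R!\tau=0$ and $|\xi|\leq R$.

\begin{proposition}\label{mean}
If $n$ is large in terms of $d$, then, uniformly in $T$,
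\[T^{3m'}\int_{\T_3}\varphi^{n/2}=O(1)\qquad\text{and}\qquad T^{3m'}\int_{\T_3\setminus\MM_R}\varphi^{n/2}\to0\quad(R\to\infty).\]
\end{proposition}

\begin{proof}
Suppose that $\varphi(\chi)>\theta$. Majorise the law of $b$ by a discrete Gaussian and expand the square. Poisson summation gives
\[\theta\ll\E_{x,x'}\exp\bigl(-T^2\|(x^2-x'^2)\chi\|^2/C\bigr).\]
Put $B=C\sqrt{\log(2/\theta)}$, so that every fixed power of $B$ is $O(1/\theta)$. Setting $u=x-x'$ and $v=x+x'$, we find $\gg\theta T^{2m}$ pairs with $|u|,|v|\leq BT$ and $\|uv\chi\|\leq B/T$.

By the box argument, $v\chi\in\Sigma_2(\theta^3/C)$ for $\gg\theta^2T^m$ values of $v$. By Lemma \ref{cover}(2), for $\gg\theta^{2+3C_1}T^m$ of them $v\chi$ lies in a single set of diameter at most $T^{-2}$. Taking differences and using the box argument again, we get $\chi\in\Sigma_3(\theta^{3+3C_1}/C)$.

By Lemma \ref{cover}, the set $\{\varphi>\theta\}$ thus has measure $O(\theta^{-C_2}T^{-3m'})$ with $C_2=C_1(3+3C_1)$, and it lies in $\MM_R$ once $R$ is large in terms of $\theta$. Take $n\geq2C_2+2$ and sum over dyadic values of $\theta$.
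\end{proof}

\section{Strongly $\A^1$-invariant sheaves}\label{secstrong}

In this appendix, $k$ has characteristic zero. We recall the following results of Morel \cite[Chapters 5 and 6]{Morel}. A sheaf of groups $G$ is strong if and only if $BG$ is $\A^1$-local. The sheaf $\pi_1$ of a pointed space is strong, and abelian strong sheaves are strict. For an $\A^1$-connected space, $\pi_1\to H_1$ is the universal homomorphism to a strict sheaf. For an $\A^1$-simply connected space, the first nonzero homotopy and reduced homology sheaves agree.

It follows that limits of strong sheaves are strong, as are $G_{-j}$ and $G^U=G(U\times-)$. A fibration with $\A^1$-local fibre and connected $\A^1$-local base has $\A^1$-local total space \cite[Lemma 2.2.10]{AWW}. Hence extensions of strong sheaves are strong, and so are quotients of strong sheaves by central strict subsheaves.

The statement on images below appears in \cite{CH}. As \cite{ABH} points out a gap in that paper, we give a proof, which follows Choudhury's argument for $H$-spaces \cite{Ch}; see also \cite{Epic}.

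\begin{lemma}\label{image}
Let $H\to G$ be a homomorphism of strong sheaves with image $H'$. The sheaf of cosets $S=G/H'$ is $\A^1$-invariant, $S(V)\to S(k(V))$ is injective for smooth irreducible $V$, and $H'$ is strong.
\end{lemma}

\begin{proof}
The fibre $\Phi$ of $BH\to BG$ is $\A^1$-local and $S=\pi_0(\Phi)$. For injectivity we may work locally and translate. So consider the class of some $g\in G(V)$ which is generically trivial. The corresponding map $V\to\Phi$ is null on a dense open subset $U$. It factors through the $\A^1$-connected space $V/U$, so the class is trivial.

For a field $F$, a section of $S$ on $\A^1_F$ lifts to $\Phi$, because $\A^1_F$ has Nisnevich homotopy dimension one. It is therefore constant. Together with injectivity, this shows that $S$ is $\A^1$-invariant. The fibration $S\to BH'\to BG$ now shows that $H'$ is strong.
\end{proof}

For a map of sheaves of sets $W\to G$, let $\langle W\rangle$ be the smallest strong subsheaf containing its image.

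\begin{lemma}\label{gen}
Let $G$ and $Q$ be strong.
\begin{enumerate}
\item Two homomorphisms $\langle W\rangle\to Q^U$ which agree on $W$ are equal.
\item If the image of $W$ is stable under conjugation, then $\langle W\rangle$ is normal in $G$.
\item If $G$ acts on $Q$ by automorphisms, the stabiliser in $G$ of a section of $Q(U)=Q^U(k)$ is strong.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Their equaliser is strong. (2) Conjugation by $g\in G(U)$ is a homomorphism $G\to G^U$, and the preimage of $\langle W\rangle^U$ is strong and contains the image of $W$. (3) The stabiliser is the equaliser of the inclusion $G\to Q^U\rtimes G$ and its conjugate by the given section.
\end{proof}

\end{document}
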